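# Sárközy's theorem in function fields with an exponent of optimal order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a set of polynomials of degree less than $n$ over $\mathbb F_q$, no two of which differ by a nonzero $k$th power. We prove that $|A|\le q^{(1-c/k)n}$ when the characteristic exceeds $k$ and $q\ge k^{C_0}$. Here $c,C_0>0$ are absolute constants, and the bound is sharp up to the value of $c$. For prime $q>k$, the best previous saving in the exponent, due to Green, was of order $1/(k^4\log q)$.

## 1. Introduction

Let $q$ be a power of the prime $p$, and let $k\ge2$. Write $r_{q,k}(n)$ for the largest size of a set of polynomials in $\mathbb F_q[T]$ of degree less than $n$ in which no two distinct elements differ by a $k$th power.

### Previous results

Green [G] proved by the Croot–Lev–Pach method that
$$r_{q,k}(n)\le 2q^{(1-c)n},\qquad c=\frac1{2k^2D_p(k)^2\log p},\tag{1}$$
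where $D_p(k)$ is the sum of the base $p$ digits of $k$. This form incorporates a remark of Sawin recorded in [G, §5].

Li and Sauermann [LS] extended Green's theorem to all polynomials with zero constant term; see also [BLW]. They recorded the optimized bound $O_{q,k}(t_{q,k}^n)$ that the method gives. Their formula satisfies $t_{q,k}\ge q/4$, so over prime fields the saving in the exponent still tends to zero as $q\to\infty$. These are the best upper bounds I know of.

The polynomials in which the coefficient of every $T^{jk}$ vanishes show that
$$r_{q,k}(n)\ge q^{n-\lceil n/k\rceil}.\tag{2}$$
When $\gcd(k,q-1)>1$ and $2k\mid n$, Naslund [N] proved that $r_{q,k}(n)\ge q^{(1-1/(2k))n}$ and conjectured that $r_{q,k}(n)\le q^{(1-1/k^2)n}$.

Over the integers, the preprints [O1, O2] give power savings with extremely small exponents depending on the degree. Fan, Lott, Magyar, Matolcsi and Ruzsa [FLMMR] obtain the saving $1/60-\varepsilon$ for cubes.

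### New results

There is an absolute constant $C_0$ for which the following two theorems hold.

**Theorem 1.** *If $p>k$ and $q\ge k^{C_0}$, then for all $n\ge1$,*
$$r_{q,k}(n)\le q^{(1-c/k)n},\qquad c=10^{-25}.$$

For $p>k$, the saving in (1) is $1/(2k^4\log p)$. Theorem 1 removes the dependence on the field and replaces $k^{-4}$ by $k^{-1}$, which is the correct order by (2). The constant is much better when $-1$ is a $k$th power, for instance when $k$ is odd.

**Theorem 2.** *If $p>k$, $q\ge k^{C_0}$ and $-1$ is a $k$th power in $\mathbb F_q$, then*
$$r_{q,k}(n)\le q^{2+(1-\frac1{70k})n}.$$
*If also $p\ge20k$, then $70$ may be replaced by $30$.*

Thus, for $p>k$ and $q\ge k^{C_0}$, Naslund's conjectured inequality holds for all $n$ once $k$ exceeds an absolute constant. It also holds for every odd $k\ge31$ if in addition $p\ge20k$ and $n\ge60k^2$.

I do not improve (1) when $p\le k$ or $q<k^{C_0}$. However, using (1) for $p<k^{C_0}$ and Theorem 1 otherwise gives a power saving that is uniform over all finite fields.

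**Corollary 3.** *There is an absolute $c'>0$ such that, for all $q$, $k$ and $n$,*
$$r_{q,k}(n)\le 2q^{(1-c'/(k^4\log k))n}.$$

### Method and credit

The main new ingredient is Theorem 4. It is an asymptotic formula for Weyl sums in residue classes, valid at every frequency, with a power saving that does not decay as $k$ grows. Bounding such sums through a singular locus is an idea of Pugin and Sawin (see [S]), and Lemma 6 is a variant of Sawin's tangent space calculation. That method alone gives too little at frequencies with highly repeated factors in the denominator, where the singular locus is large. We handle these by a weighted degeneration.

Section 4 deduces Theorem 2 using a Ramanujan sum weight of the kind used in [FLMMR].

Sections 5–7 deduce Theorem 1 by the strategy of [O1]. The reflection-positive laws with marked blocks, the signed Fourier lifts and the induction on scale all come from there. I give a smaller version of that construction with full proofs, because its size must be independent of $k$ and all estimates must be uniform in $q$.

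Besides the Gauss sum bound, we use two published results.

* **Hooley–Katz [H].** Let $X\subset\mathbb P^N$ be a hypersurface of degree $d$ over $\mathbb F_Q$ whose singular locus has dimension at most $\sigma\le N-3$. Then $|X(\mathbb F_Q)|=|\mathbb P^{N-1}(\mathbb F_Q)|+O_{N,d}(Q^{(N+\sigma)/2})$.
* **Bombieri [B].** Let $F\in\mathbb F_q[x_1,\dots,x_N]$ have degree at most $k$, and let $\psi$ be a nontrivial additive character of $\mathbb F_q$. There are complex numbers $\alpha_i,\beta_j$, at most $(4k+9)^{N+1}$ in total, such that $\sum_{x\in\mathbb F_{q^r}^N}\psi(\operatorname{Tr}F(x))=\sum\alpha_i^r-\sum\beta_j^r$ for all $r\ge1$.

## 2. Notation

From now on $p>k$. The letter $C$ and implied constants are absolute unless stated otherwise, and may change from line to line. Outside Section 3 we assume $q\ge k^{C_0}$, with $C_0$ large in terms of these constants. Norms are taken with respect to probability measures.

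Let $S_d$ be the space of forms of degree $d$ in $\mathbb F_q[X,Y]$. Call $A\subset S_{km}$ *free* if no two distinct elements differ by $b^k$ with $b\in S_m$. Let $\alpha_m$ be the largest density of a free set. Splitting into cosets and homogenizing gives
$$r_{q,k}(n)\le\alpha_mq^n,\qquad m=\lfloor (n-1)/k\rfloor,\qquad m+1\ge n/k.\tag{3}$$

A *prime* $P$ is an irreducible form, one being chosen from each class of scalar multiples. A *divisor* $E$ is a product of primes, and $|E|=q^{\deg E}$. There are at most $2q^j$ divisors of degree $j$.

Let $\mathbb F_P$ be the field of order $|P|$, and put
$$\mathcal O_P=\mathbb F_P[[\pi]],\qquad \mathcal O=\prod_P\mathcal O_P,\qquad\Omega=\prod_P\mathbb F_P.$$
Map a form $a$ to $a(x_P+\pi,1)\in\mathcal O_P$, where $x_P$ is a fixed root of $P(x,1)$. For $P=Y$, use $a(1,\pi)$ instead. By the Chinese remainder theorem,
$$S_d\to\mathcal O/E\mathcal O\ \text{ has kernel }ES_{d-\deg E},\text{ and is onto if }\deg E\le d+1.\tag{4}$$

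Let $\Gamma$ be the group of $\mathbb F_q$-linear maps $\gamma=\sum_P\gamma_P:\mathcal O\to\mathbb F_q$ that vanish on some $E\mathcal O$. The least such $E$ is the *conductor* $M(\gamma)$. Fix a nontrivial additive character $\psi$ of $\mathbb F_q$, and put $e_\gamma=\psi\circ\gamma$. The $e_\gamma$ with squarefree conductor are the characters of $\Omega$.

Suppose $\gamma_P$ has conductor $P^j$ with $j\ge2$. Then $e_{\gamma_P}(b^k)$ has mean zero on each nonzero class modulo $\pi$, as one sees by varying the coefficient of $\pi^{j-1}$ in $b$. Together with the Gauss sum bound, this gives, for every $\gamma_P\ne0$,
$$\Big|\mathop{\mathbb E}_{b\in\mathcal O_P}e_{\gamma_P}(b^k)\Big|\le(k-1)|P|^{-1/2},\qquad
\Big|\mathop{\mathbb E}_{b\in\mathcal O_P^\times}e_{\gamma_P}(b^k)\Big|\le2k|P|^{-1/2}.\tag{5}$$

By (5) and Parseval's identity, a free subset of $\mathbb F_q$ of density $\alpha$ satisfies $\alpha^2\le2kq^{-1/2}\alpha$. Splitting $S_{km}$ into cosets of $\mathbb F_qY^{km}$, we obtain
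$$\alpha_m\le 2kq^{-1/2}\le q^{-1/3}.\tag{6}$$

## 3. Weyl sums with a saving independent of the degree

Put
$$\kappa=\max\Big(\frac12,\,1-\frac{k-1}p\Big),\qquad
\theta=\frac{\kappa^2}{2\kappa^2+8\kappa+4},\qquad
\tau=\Big(1+\frac2\kappa\Big)\theta.$$
Then $1/34\le\theta\le1/14$ and $\theta<\tau\le3/14$. Moreover,
$$\kappa(\tau-\theta)=2\theta=\kappa-(2+\kappa)(\theta+\tau).\tag{7}$$

Call a linear functional $\xi$ on $S_{km}$ *major* if it is the restriction of some $\gamma\in\Gamma$ with $M(\gamma)\mid D^k$, where $\deg D\le\tau m$. By (4), this $\gamma$ is unique.

**Theorem 4.** *Let $p>k$, and let $\mathcal C\subset\mathcal O$ be a residue class modulo a divisor $E$ with $\deg E\le\theta m$. For every linear functional $\xi$ on $S_{km}$,*
$$\mathop{\mathbb E}_{b\in S_m\cap\mathcal C}\psi(\xi(b^k))
=1_{\xi\text{ major}}\mathop{\mathbb E}_{b\in\mathcal C}e_\gamma(b^k)+O(\Delta),
\qquad\Delta=k^{C(m+1)}q^{1-\theta m}.$$

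### Two lemmas

Write $\operatorname{Crit}F$ for the common zero set, over $\overline{\mathbb F}_q$, of the partial derivatives of $F$.

**Lemma 5.** *Let $F\in\mathbb F_q[x_1,\dots,x_N]$ have degree at most $k$. Give the variables positive rational weights, and let $F_0$ be the part of $F$ of highest weight. If $\operatorname{Crit}F_0$ has codimension at least $s$, where $s\le N$, then*
$$|\mathbb E_x\psi(F(x))|\le(4k+9)^{N+1}q^{1-s/2}.$$

*Proof.* We may assume that $s$ is an integer with $s\ge3$, and that the weights $w_i$ are integers. We first prove, for all $Q=q^r$, that
$$\mathop{\mathbb E}_{x\in\mathbb F_Q^N}\psi(\operatorname{Tr}F(x))=O(Q^{1-s/2}).\tag{8}$$
In this proof, implied constants may depend on everything except $r$.

Suppose first that all weights are $1$. Let $X_a$ be the projective closure of $\{F=a\}$. Its singular points at infinity lie in the projectivization of $\operatorname{Crit}F_0$, so its singular locus has dimension at most $N-s$. Its part at infinity does not depend on $a$. By Hooley–Katz, the number of solutions of $F=a$ is a quantity independent of $a$, plus $O(Q^{N-s/2})$. Summing against $\psi(\operatorname{Tr}a)$ proves (8).

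For general weights, substitute
$$x_i=g_i(y)=\sum_{l=1}^{2N}\prod_{j=1}^{w_i}y_{ilj}.$$
The nontrivial Fourier coefficients of the distribution of $g(y)$ are $O(Q^{-2N})$. The substitution therefore changes the mean in (8) by $O(Q^{-N})$. The map $g$ is smooth outside a set of codimension at least $2N$, so $\operatorname{Crit}(F_0\circ g)$ has codimension at least $s$. Since $F_0\circ g$ is the top homogeneous part of $F\circ g$, the first case gives (8).

Finally, cancel common terms in Bombieri's formula. By (8), the generating function of the exponential sums has no pole in $|z|<q^{-(N+1-s/2)}$. Hence all remaining $\alpha_i,\beta_j$ have modulus at most $q^{N+1-s/2}$. Now take $r=1$. ∎

Say that a nonzero form *kills* a functional on $S_n$ if the functional vanishes on all its multiples of degree $n$. We extend scalars without comment.

**Lemma 6.** *Let $\xi$ be a functional on $S_{kd}$ defined over $\overline{\mathbb F}_q$. Let $Z\subset\mathbb P(S_d)$ be irreducible and locally closed, and suppose that $b^{k-1}$ kills $\xi$ for all $b\in Z$. Then, over an extension field, the generic point of $Z$ has a factor $D$ such that $D^{k-1}$ kills $\xi$ and*
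$$\kappa\deg D\le d-\dim Z.$$

*Proof.* After a linear change of variables, dehomogenize the generic point as $b=\prod_i(T-x_i)^{e_i}$, with distinct $x_i$ and $\sum e_i=d$. The field $K$ generated over $\overline{\mathbb F}_q$ by the $x_i$ has transcendence degree $\dim Z$.

Let $\lambda_{ij}(f)$ be the coefficient of $(T-x_i)^j$ in the expansion of $f$ at $x_i$. Since $b^{k-1}$ kills $\xi$,
$$\xi=\sum_i\sum_{j<(k-1)e_i}c_{ij}\lambda_{ij},\qquad c_{ij}\in K.$$
Call $i$ *used* if some $c_{ij}$ is nonzero. Put $D=\prod_{i\text{ used}}(T-x_i)^{e_i}$. Then $D^{k-1}$ kills $\xi$.

Let $\partial$ be a derivation of $K$ over $\overline{\mathbb F}_q$. Applying it to the constants $\xi(T^l)$, $0\le l\le kd$, gives
$$\sum_{i,j}\big((\partial c_{ij})\lambda_{ij}+(j+1)c_{ij}(\partial x_i)\lambda_{i,j+1}\big)=0.$$
There are at most $kd$ functionals $\lambda_{ij}$ with $j\le(k-1)e_i$, so they are linearly independent by Hermite interpolation. For a used $i$, take the largest $j$ with $c_{ij}\ne0$. The coefficient of $\lambda_{i,j+1}$ gives $(j+1)\partial x_i=0$.

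Thus $\partial x_i=0$ for a used $i$ unless $(k-1)e_i\ge p$. In that exceptional case,
$$e_i\ge\max\big(2,\,p/(k-1)\big)=1/(1-\kappa).$$
The derivations form a $K$-space of dimension at least $\dim Z$, and each is determined by its values on the $x_i$. Counting the unused and the exceptional indices gives
$$\dim Z\le(d-\deg D)+(1-\kappa)\deg D.\qquad∎$$

### Proof of Theorem 4

We may assume $\theta m>1$, since otherwise the assertion is trivial.

**Case 1: $\xi$ is not major.** Write $b=b_0+Ec$ with $c\in S_d$ and $d=m-\deg E$. Put $\xi'=\xi(E^k\,\cdot)$. The degree $k$ part of the phase is $\xi'(c^k)$. Its critical locus is $\{c:\xi'(c^{k-1}S_d)=0\}$. By Lemma 5, it suffices to show that this locus has codimension at least $2\theta m$.

Suppose not. Lemma 6 and (7) give a form $D$ over an extension field such that $D^{k-1}$ kills $\xi'$ and
$$\deg D<(\tau-\theta)m\le d/2.$$
Let $M$ be a form of least degree killing $\xi'$. Killing is a linear condition defined over $\mathbb F_q$, so we may take $M$ over $\mathbb F_q$.

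If two forms have degrees summing to at most $kd$, their multiples in $S_{kd}$ span the multiples of their gcd, by a dimension count. Hence $\gcd(M,D^{k-1})$ kills $\xi'$, and so $M\mid D^{k-1}$.

Primes have no repeated roots, so $D_0=\prod_PP^{\lceil v_P(M)/(k-1)\rceil}$ divides $D$. Now $(ED_0)^k$ kills $\xi$, and $\deg ED_0\le\tau m$. By (4), $\xi$ is major, a contradiction.

**Case 2: $\xi$ is major, with $M(\gamma)\mid D^k$.** Put $G=ED$, so that $\deg G\le(\theta+\tau)m$. By (4), it suffices to prove the formula when $\mathcal C$ is a class modulo $G$.

*Local phases.* Let $P\mid G$. If the class is zero modulo $P^{v_P(G)}$, then $\gamma_P(b^k)=0$ on it. Otherwise the $P$-component of $b$ is $\pi^vu$, with $v<v_P(G)$ fixed and $u=\sum u_j\pi^j$. The class prescribes $u_0\ne0,u_1,\dots,u_{e-1}$, where $e=v_P(G)-v$. Unless $\gamma_P$ vanishes on $\pi^{kv}\mathcal O_P$, we have
$$\gamma_P(b^k)=\operatorname{Tr}_{\mathbb F_P/\mathbb F_q}\sum_{i\le h}a_i\,[\pi^i]u^k,\qquad a_h\ne0,\quad h<ke.\tag{9}$$
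Here $[\pi^i]$ extracts a coefficient. Call $P$ *active* if $h\ge e$. We add a subscript $P$ to these quantities when needed.

If no prime is active, the phase is constant on $\mathcal C$ and the formula is exact.

Suppose some $P$ is active. The free variable $u_h$ occurs in (9) only through $\operatorname{Tr}(ka_hu_0^{k-1}u_h)$, so the mean over $\mathcal C$ is zero. It remains to bound the mean over the affine space $S_m\cap\mathcal C$, which has dimension $N=m+1-\deg G$.

*Choice of weights.* For active $P$ and $j\ge e_P$, give the coordinate $u_{P,j}$ weight $j/h_P$ and multiplicity $\deg P$. If the coordinates of weight at most $1$ have total multiplicity at most $N$, they are jointly uniform by (4), and the mean is zero.

Otherwise, let $\lambda\le1$ be least such that the coordinates of weight at most $\lambda$ have total multiplicity greater than $N$. Call a coordinate *low* if its weight is less than $\lambda$. Let $n_P$ be the number of low coordinates at $P$. Summing over active primes,
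$$\sum n_P\deg P\le N<\sum(n_P+1)\deg P.\tag{10}$$

By (4), we can partition $S_m\cap\mathcal C$ into affine subspaces on each of which the low coordinates form a coordinate system. Here we expand each low coordinate in an $\mathbb F_q$-basis of $\mathbb F_P$, and give its components its weight. Fix one such subspace.

Every other $u_{P,j}$ with $j\ge1$ has weighted degree strictly less than $j/h_P$. Indeed, it is constant if $j<e_P$. Otherwise it is an affine function of low coordinates, and $j/h_P\ge\lambda$. So the phase has weighted degree at most $1$, and its part of weight $1$ is
$$F_0=\sum_{P\text{ active}}\operatorname{Tr}\big(a_{P,h_P}[\pi^{h_P}]U_P^k\big),\qquad
U_P=u_{P,0}+\sum_{j=e_P}^{e_P+n_P-1}u_{P,j}\pi^j.$$
After a linear change of variables over $\overline{\mathbb F}_q$, each trace splits into $\deg P$ polynomials of the form $a[\pi^h]U^k$, with $a\neq0$. All these polynomials involve disjoint sets of variables.

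*The critical locus.* We claim that each of them, in its $n=n_P$ variables, has critical locus $Z$ of codimension at least $\kappa(n+1)-2e$. This is trivial if $n=0$. Otherwise put $d=e+n-1$, so that $d<h$. The equations of $Z$ are
$$[\pi^{h-j}]U^{k-1}=0\qquad(e\le j\le d).$$
They are weighted homogeneous of positive weight, so every component of $Z$ contains the origin. The $e$ analogous equations with $0\le j<e$ also hold at the origin. Imposing them leaves an irreducible set $Z'$ with $\dim Z'\ge\dim Z-e$.

Since $u_0\ne0$ is fixed, $Z'$ embeds in $\mathbb P(S_d)$. On $Z'$, the form $U^{k-1}$ kills the functional $[\pi^h]$ on $S_{kd}$. Lemma 6 gives a factor $D'$ of the generic $U$ such that $D'^{\,k-1}$ kills this functional and $\dim Z'\le d-\kappa\deg D'$.

But $D'$ is nonzero at $\pi=0$, so $[\pi^h](\pi^hD'^{\,k-1})\ne0$. This forces
$$kd-(k-1)\deg D'<h<ke,$$
and hence $\deg D'\ge d-e+1=n$. Therefore
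$$\operatorname{codim}Z\ge n-(e+d-\kappa n)=\kappa n+1-2e,$$
which proves the claim.

By the claim, (10) and (7),
$$\operatorname{codim}\operatorname{Crit}F_0\ge\kappa N-2\deg G\ge\kappa m-(2+\kappa)(\theta+\tau)m=2\theta m.$$
In particular $F_0\ne0$. Lemma 5, applied on each subspace, completes the proof. ∎

### Weighted sums

Let $w=\sum_ic_i|E_i|1_{\mathcal C_i}$, where $\mathcal C_i$ is a class modulo $E_i$ and $\deg E_i\le\theta m$. Call $\sum|c_i|$ the *mass* of this expression. Put
$$\Sigma_w(\xi)=\mathop{\mathbb E}_{b\in S_m}w(b)\psi(\xi(b^k)),\qquad
I_w(\gamma)=\mathop{\mathbb E}_{b\in\mathcal O}w(b)e_\gamma(b^k).$$
Theorem 4 gives
$$\Sigma_w(\xi)=1_{\xi\text{ major}}I_w(\gamma)+O\Big(\Delta\sum|c_i|\Big).\tag{11}$$

Write $\hat f(\xi)=\mathbb E_af(a)\psi(-\xi(a))$. If $f=1_A$ with $A\subset S_{km}$ free, and $f_1$ is real and supported on $A$, then
$$\sum_\xi\overline{\hat f_1(\xi)}\hat f(\xi)\Sigma_w(\xi)
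=\mathop{\mathbb E}_{a,b}f_1(a)f(a+b^k)w(b)=q^{-m-1}w(0)\,\mathbb Ef_1.\tag{12}$$

## 4. Proof of Theorem 2

Put $r=\theta m$, $\rho=2kq^{-1/2}\le1/2$ and $\rho_P=\rho^{\deg P}$. With $\mu$ the Möbius function, take
$$w=\sum_{\deg D\le r}\rho^{\deg D}\sum_{E\mid D}\mu(D/E)|E|1_{E\mathcal O}.$$
Its mass is at most $4(4k)^rq^{r/2}$, and $|w(0)|\le4(4k)^rq^{3r/2}$.

Fix $\gamma$. For each prime $P$, put $l=l_P=\lceil v_P(M(\gamma))/k\rceil$ and
$$s_j=\mathop{\mathbb E}_{b\in\pi^j\mathcal O_P}e_{\gamma_P}(b^k)\quad(j\ge0),\qquad s_{-1}=0.$$
The $s_j$ are real because $-1$ is a $k$th power. We have $s_j=1$ for $j\ge l$. For $0\le j<l-1$, the vanishing on units noted before (5) gives $s_j=s_{j+1}/|P|$.

By (5), it follows that $|s_j|\le(k-1)|P|^{-(l-j)/2}$ for $0\le j<l$. Since $\rho_P\ge2k|P|^{-1/2}$, we get $\sum_{0\le j<l}\rho_P^j|s_j|\le\rho_P^l/2$. So the numbers $a_{P,j}=\rho_P^j(s_j-s_{j-1})$ vanish for $j>l$ and satisfy
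$$\sum_{j\ge0}a_{P,j}=\rho_P^l+(1-\rho_P)\sum_{0\le j<l}\rho_P^js_j>0,\qquad\sum_{j\ge0}|a_{P,j}|\le2\rho_P^l.$$

With $D_\gamma=\prod P^{l_P}$, we have
$$I_w(\gamma)=\sum_{\substack{D\mid D_\gamma\\ \deg D\le r}}\ \prod_{P\mid D_\gamma}a_{P,v_P(D)}.$$
This is positive if $\deg D_\gamma\le r$. Otherwise its modulus is at most $(2\rho)^{\deg D_\gamma}\le(2\rho)^r$. Also $I_w(0)=1$. By (11),
$$\operatorname{Re}\Sigma_w(\xi)\ge1_{\xi=0}-\eta\quad\text{for all }\xi,\qquad\eta=k^{C(m+1)}q^{1-\theta m/2}.$$

Apply (12) with $f_1=f=1_A$, where $A$ has density $\alpha_m$. Parseval's identity gives $\alpha_m^2-\eta\alpha_m\le\eta\alpha_m$, so $\alpha_m\le2\eta$.

Since $\theta/2\ge1/68$, for large $C_0$ we obtain $\alpha_m\le q^{2-(m+1)/70}$. If $p\ge20k$, then $\kappa\ge0.95$ and $\theta/2>0.0336>1/30$, so $70$ may be replaced by $30$. Now apply (3). ∎

## 5. A reflection-positive law

In general the local sums are not real. Following [O1], we use reflection positivity in place of Fourier positivity.

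Let $B=\mathbb Z/6$, $V=B^{13}$ and $t=|V|=6^{13}$. A *half* of $B$ is a set $B^+=\{i,i+1,i+2\}$. The reflection $\sigma(x)=2i-1-x$ exchanges it with its complement.

A *cut* consists of an index $j\in\{1,\dots,13\}$ and a half $B^+$. Given a cut, let $\sigma$ act on the $j$th coordinate of $V$, and put $V^+=\{v:v_j\in B^+\}$. For a tuple $(x_v)_{v\in V}$, write
$$x^+=(x_v)_{v\in V^+},\qquad x^-=(x_{\sigma v})_{v\in V^+}.$$
A measure on tuples is *reflection positive* if, for every cut, the bilinear form $\int F(x^+)F'(x^-)$ on real functions is symmetric and positive semidefinite.

Put $u^*=(0,\dots,0)$ and $v^*=(2,\dots,2)$.

**Proposition 7.** *Let $\mathbb F=\mathbb F_P$ and $Q=|P|$, and let $H$ be the group of nonzero $k$th powers in $\mathbb F$. There are probability measures $\nu_P,\nu_P^\circ$ on $\mathbb F^V$ with the following properties.*

1. *Both are invariant under $(x_v)\mapsto(hx_v+a)$, for $h\in H$ and $a\in\mathbb F$.*
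2. *$\nu_P$ is reflection positive.*
3. *Under $\nu_P^\circ$, the pair $(x_{u^*},x_{v^*})$ is uniform on $\{(x,x'):x'-x\in H\}$.*
4. *The measure $|\nu_P^\circ-\nu_P|$ has mass at most $Q^{-2}$.*
5. *Under either measure, for every $v$ and every real $g$ of mean zero on $\mathbb F$,*
$$\big\|\mathbb E[g(x_v)\mid x_u,\ u\ne v]\big\|_2\le Q^{-1/7}\|g\|_2.$$

*Proof.* **Graph estimates.** Put $\varphi=(Q/|H|)1_H$. Its nonzero value lies in $[1,2k]$. By (5), the kernel $\varphi(y-x)-1$ has operator norm at most $2kQ^{-1/2}$.

Consider a loopless digraph on at most $t$ vertices, with at most one edge between any two vertices. Put $W(y)=\prod_{u\to v}\varphi(y_v-y_u)$. Then
$$|\mathbb EW-1|\le k^CQ^{-1/2}.\tag{13}$$
If all edges cross a bipartition, and $W$ is viewed as a kernel between the two sides, then
$$\|W-1\|_{\rm op}\le k^CQ^{-1/2}.\tag{14}$$
To prove both, replace the factors by $1$ one at a time. At each step, fix all variables except the endpoints of the current edge. Every other factor depends on at most one endpoint, so the one-edge bound applies. For (14), finish by Cauchy–Schwarz in the fixed variables.

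**An auxiliary law.** Choose a random map $s:B\to\{1,2,3\}$ with probability proportional to
$$\exp\Big(2\sum_{i\in B}1_{s(i)=s(i+1)}+\sum_{i=0}^21_{s(i)=s(i+3)}\Big).$$
This law is invariant under rotations and reflections of $B$. For any half, the probability that $(s^+,s^-)=(a,b)$ has the form
$$h(a)h(b)\exp\Big(\sum_{i,j}\mathsf M_{ij}1_{a_i=b_j}\Big),\qquad h>0,\qquad
\mathsf M=\begin{pmatrix}2&0&1\\0&1&0\\1&0&2\end{pmatrix}.$$
Since $\mathsf M$ is positive definite, the exponent is $\langle z_a,z_b\rangle$ for distinct Euclidean vectors $z_a$. The matrix $(\exp\langle z_a,z_b\rangle)$ is positive definite, as one sees by expanding the exponential and using polynomial interpolation. Hence there is an absolute $c_0>0$ such that, for all real $G$,
$$\mathbb E\,G(s^+)G(s^-)\ge c_0\sum_aG(a)^2.\tag{15}$$

**Construction.** The map $c(x)=x+2(-1)^x$ on $B$ commutes with each reflection $\sigma$. Neither $c$ nor $c^2$ has a fixed point.

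For $J\subset\{1,\dots,13\}$, let $V_J$ be obtained from $V$ by replacing the factors indexed by $J$ with $\{1,2,3\}$. Draw $u\to v$ in $V_J$ if $v_j=c(u_j)$ for at least seven indices $j\notin J$. There are no loops or opposite edges. Let $W_J$ be the corresponding product of factors $\varphi$.

Let $s:V\to V_J$ be the identity in the coordinates outside $J$, and an independent auxiliary random map $s_j$ in each coordinate $j\in J$. Define a measure $\nu_J$ by
$$\int F\,d\nu_J=\mathop{\mathbb E}_s\mathop{\mathbb E}_{y\in\mathbb F^{V_J}}W_J(y)F(y\circ s).$$
Put $\varepsilon=Q^{-1/3}$. Let $\nu_P$ be the normalization of $\sum_J\varepsilon^{|J|}\nu_J$, and let $\nu_P^\circ$ be the normalization of $\sum_{|J|\le6}\varepsilon^{|J|}\nu_J$.

Property 1 holds for every $\nu_J$. If $|J|\le6$, then $s(u^*)\to s(v^*)$, so property 3 follows from property 1. By (13), each $\nu_J$ has mass between $1/2$ and $2$. The mass in property 4 is therefore $O(\varepsilon^7)$, which is at most $Q^{-2}$.

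**Property 2.** Fix a cut $(j,B^+)$. Each $\nu_J$ is $\sigma$-invariant, which gives symmetry.

Pair each $J\not\ni j$ with $J'=J\cup\{j\}$, and condition on the maps $s_i$ for $i\in J$. Identify $B^+$ with $\{1,2,3\}$. This identifies the plus half of $V_J$ with $V_{J'}$. Under $\nu_J$ we then have $F(x^\pm)=\tilde F(y^\pm)$ for a function $\tilde F$ on $\mathbb F^{V_{J'}}$.

Separate the edges inside the two halves from the crossing edges:
$$W_J=W^+(y^+)W^+(y^-)W^\times(y^+,y^-).$$
Every edge of $V_{J'}$ is an edge of the plus half, so $(W^+)^2\le k^CW_{J'}$. Apply (14) to $W^\times$. The constant kernel contributes a square, so the quadratic form of $\nu_J$ at $F$ is at least
$$-k^CQ^{-1/2}\,\mathbb E\,W_{J'}\tilde F^2.$$

For $\nu_{J'}$, fix $y$ and apply (15) to $s_j$. Keep only the term where $a$ is our identification of $B^+$ with $\{1,2,3\}$. This shows that the quadratic form of $\nu_{J'}$ at $F$ is at least $c_0\,\mathbb E\,W_{J'}\tilde F^2$. Since $c_0\varepsilon\ge k^CQ^{-1/2}$, the form of $\nu_J+\varepsilon\nu_{J'}$ is nonnegative. Summing over $J$ proves property 2.

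**Property 5.** Conditioning also on $J$ can only increase the norm. The components with $J\ne\emptyset$ contribute $O(\varepsilon)\|g\|_2^2$ to its square.

Write $W_\emptyset=W'W''$, where $W''$ contains the edges at $v$. Put $a=\mathbb E_{y_v}g(y_v)W''$ and $d=\mathbb E_{y_v}W''$. The component $J=\emptyset$ contributes $O(\mathbb E\,W'a^2/d)$, with $0/0=0$. By (14) and Cauchy–Schwarz,
$$\mathbb Ea^2\le k^CQ^{-1}\|g\|_2^2,\qquad\mathbb E(d-1)^2\le k^CQ^{-1},\qquad a^2/d\le k^C\|g\|_2^2.$$
Splitting according to whether $d\ge1/2$ bounds this contribution by $k^CQ^{-1}\|g\|_2^2$. The total is at most $Q^{-2/7}\|g\|_2^2$. ∎

All functions on $\Omega$ below depend on finitely many coordinates. Define
$$\Lambda((g_v))=\int\prod_{v\in V}g_v(x_v)\,d\Big(\bigotimes_P\nu_P\Big).$$
Define $\Lambda^\circ$ in the same way from the $\nu_P^\circ$. We write $\Lambda(g)$ or $\Lambda^\circ(g)$ when every $g_v$ equals $g$.

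**Lemma 8.** *For real functions, the following hold.*

(a) *$\Lambda(g)\ge0$ and $|\Lambda((g_v))|\le\max_v\Lambda(g_v)$.*

(b) *If $g$ is a convex combination of functions $g_i$, then $\Lambda(g)\le\max_i\Lambda(g_i)$. The value $\Lambda(g)$ is invariant under substitutions $x\mapsto u^kx+a$ with $u\in\Omega^\times$. It does not increase when $g$ is averaged over some coordinates. In particular, $\Lambda(g)\ge(\mathbb Eg)^t$.*

(c) *If some $g_v$ involves only characters with conductor of degree greater than $r$, then $|\Lambda((g_v))|$ and $|\Lambda^\circ((g_v))|$ are at most $q^{-r/7}\prod_v\|g_v\|_{2t}$.*

*Proof.* Part (a) is the chessboard argument of [FILS]. Tensor products preserve reflection positivity, so $\Lambda(g)\ge0$.

The *fold* $\phi:V\to V$ of a cut is the identity on $V^+$ and $\sigma$ elsewhere. Let $\phi'$ be the fold onto the opposite half. For any assignment $\mathbf g$ of functions to $V$, Cauchy–Schwarz gives
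$$|\Lambda(\mathbf g)|^2\le\Lambda(\mathbf g\circ\phi)\Lambda(\mathbf g\circ\phi').$$
So if $\mathbf g$ maximizes $|\Lambda|$ among assignments with values in $\{g_v\}$, then so does $\mathbf g\circ\phi$. Folding $B$ successively onto $\{0,1,2\}$, $\{1,2,3\}$ and $\{2,3,4\}$ maps everything to $2$. Doing this in each coordinate shows that a constant assignment is a maximizer.

Part (b) follows from (a), multilinearity and property 1, since averaging over coordinates is averaging over translates.

For (c), the conditional expectation given $(x_u)_{u\ne v}$ is a tensor product of local operators. Each fixes constants, preserves mean zero, and has norm at most $|P|^{-1/7}$ on functions of mean zero. Hence it maps $g_v$ to a function of norm at most $q^{-r/7}\|g_v\|_2$. Finish by Cauchy–Schwarz and Hölder, using that each $x_u$ is uniform. ∎

## 6. Fourier lifts

For $f:S_d\to[0,1]$ and squarefree $M$, define real functions on $\Omega$ by
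$$f_M=\sum_{M(\gamma)=M}\hat f(\gamma)e_\gamma,\qquad f_{\le r}=\sum_{\substack{M\text{ squarefree}\\\deg M\le r}}f_M.$$
Here $\hat f(\gamma)=\mathbb E_af(a)e_\gamma(-a)$.

Put $\Omega_E=\prod_{P\mid E}\mathbb F_P$. Suppose $EM$ is squarefree, $\deg E\le d+1$ and $z\in\Omega_E$. Orthogonality gives
$$\sum_{E'\mid E}f_{E'M}(z,x)=\sum_{M(\gamma)=M}\ \mathop{\mathbb E}_{a\equiv z\ (E)}f(a)e_\gamma(x-a).\tag{16}$$

The next proof uses the global hypercontractive inequality of [KLLM], which we reprove in the form needed. Such inequalities were first applied to Sárközy's problem in [GS].

**Lemma 9.** *Let $2r\le d$, and let $g$ be the sum of any subfamily of the $f_M$ with $\deg M\le r$. Then $\|g\|_2\le1$ and $\|g\|_{2t}\le C^r$.*

*Proof.* The first bound is Bessel's inequality, by (4).

Put $s=2t$. Let $a$ be a vector and $Z$ a random vector of mean zero in a real Hilbert space. For $0<\varrho\le1$, Taylor's formula gives
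$$\mathbb E\|a+\varrho Z\|^s\le\|a\|^s+C\varrho^2\big(\|a\|^{s-2}\mathbb E\|Z\|^2+\mathbb E\|Z\|^s\big).$$
For a small absolute $\varrho$, this is at most $(\mathbb E\|a+Z\|^2)^{s/2}+\mathbb E\|Z\|^s$.

Let $h=\sum h_M$ be a Hilbert-valued function on $\Omega$, decomposed by conductor, and put $h^S=\sum_{M:\,S\mid M}h_M$. Write $\omega(M)$ for the number of prime factors of $M$. Then
$$\Big\|\sum_M\varrho^{\omega(M)}h_M\Big\|_s^s\le\sum_S\mathop{\mathbb E}_{z\in\Omega_S}\|h^S(z,\cdot)\|_2^s.\tag{17}$$
This follows by induction on the number of coordinates. Apply the preceding inequality in one coordinate. Absorb that coordinate into the Hilbert space in the first term, and fix it in the second.

Take $h_M=\varrho^{-\omega(M)}f_M$ for the selected $M$, and $h_M=0$ otherwise. By Möbius inversion in (16), the function
$$\sum_{\substack{SM\text{ squarefree}\\\deg SM\le r}}f_{SM}(z,\cdot),$$
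where the sum is over $M$, is a signed sum of $2^{\omega(S)}$ functions, one for each $E\mid S$. Each has $L^2$ norm at most $1$ by Bessel's inequality, because its characters are orthonormal on the class $a\equiv z\pmod E$ by (4).

Components with different $M$ are orthogonal, so $\|h^S(z,\cdot)\|_2\le(2/\varrho)^r$. Also,
$$\sum_S\|h^S\|_2^2=\sum_M2^{\omega(M)}\|h_M\|_2^2\le(2/\varrho)^{2r}.$$
Hence the right side of (17) is at most $(2/\varrho)^{rs}$. ∎

**Lemma 10.** *Let $f=1_A$ with $A\subset S_{km}$ free. Put $r=m/100$ and $G=f_{\le r}$. Let $E$ be squarefree with $\deg E\le r/10$, and let $z\in\Omega_E$ and $\beta\in\Omega_E^\times$. Choose $x\in\Omega$ and $b\in\Omega^\times$ independently and uniformly, subject to $x\equiv z$ and $b\equiv\beta\pmod E$. Then*
$$|\mathbb E\,G(x)G(x+b^k)|\le q^{2-r/5}.$$

*Proof.* Use the sieve weight
$$w(b)=|E|1_{b\equiv\beta\ (E)}\sum_D\prod_{P\mid D}\frac{1-|P|1_{P\mid b}}{|P|-1},$$
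where $D$ runs over squarefree divisors coprime to $E$ of degree at most $r$. Its moduli have degree at most $\theta m$, its mass is at most $4^{r+1}$, and $|w(0)|\le4|E|q^r$.

Let $K(\gamma)$ be the mean of $e_\gamma(b^k)$ over $b\in\mathcal O^\times$ with $b\equiv\beta\pmod E$. It vanishes unless $M(\gamma)$ is squarefree. Let $M'$ be the product of the primes dividing $M(\gamma)$ but not $E$.

Each local factor in the sieve sum has mean zero, so only $D\mid M'$ contribute to $I_w(\gamma)$. Adding $1$ to the local factor gives the normalized indicator of the units. Hence $I_w(\gamma)=K(\gamma)$ if $\deg M'\le r$. In all cases, (5) gives
$$|I_w(\gamma)|,\ |K(\gamma)|\le\prod_{P\mid M'}4k|P|^{-1/2}\le|M'|^{-2/5}.$$

Let $\Gamma_0$ consist of the $\gamma$ with squarefree conductor of degree at most $9r/10$. Their restrictions to $S_{km}$ are distinct and major. If $\gamma\notin\Gamma_0$, then either $\deg M'>4r/5$, or $I_w(\gamma)=K(\gamma)=0$. So both quantities have modulus at most $q^{-8r/25}$ outside $\Gamma_0$.

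The error in (11) is $O(q^{3/2-r})$. Apply (12) with $f_1=|E|1_{a\equiv z\ (E)}f$, for which $\mathbb Ef_1\le1$ and $\|f_1\|_2\le q^{r/10}$. Cauchy–Schwarz and Parseval's identity give
$$\sum_{\gamma\in\Gamma_0}\overline{\hat f_1(\gamma)}\hat f(\gamma)K(\gamma)=O(q^{3/2-r/5}).\tag{18}$$

Put $G_1=|E|1_{x\equiv z\ (E)}G$, so that $\|G_1\|_2\le q^{r/10}$. The mean in the lemma equals $\sum_\gamma\overline{\hat G_1(\gamma)}\hat G(\gamma)K(\gamma)$, summed over characters of $\Omega$.

For $\gamma\in\Gamma_0$ we have $\hat G(\gamma)=\hat f(\gamma)$ and $\hat G_1(\gamma)=\hat f_1(\gamma)$. The latter holds because shifting $\gamma$ by a character modulo $E$ leaves a squarefree conductor of degree at most $r$. These terms therefore give (18). The other terms total at most $q^{r/10-8r/25}\le q^{-r/5}$. ∎

## 7. Proof of Theorem 1

Put $\delta=1/(2000t)$, and define
$$\Phi(m)=\max\big\{\Lambda((1_A)_{\le\delta m}):A\subset S_{km}\text{ free}\big\}.$$
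By Lemma 8(b), $\alpha_m^t\le\Phi(m)$. We shall prove that
$$\Phi(m)\le C^{m+1}q^{2-\delta m/14}+2t\sum_{1\le\ell\le\delta m/2}q^{-\ell}\Phi(m-\ell).\tag{19}$$
Fix a free set $A$, and put $f=1_A$, $R=\delta m$ and $g=f_{\le R}$.

**Step 1: bounding $\Lambda^\circ(g)$.** Let $r=m/100=20tR$. Replace $g$ by $G=f_{\le r}$ in the positions $u^*$ and $v^*$. By Lemmas 8(c) and 9, this changes $\Lambda^\circ(g)$ by at most $C^{m+1}q^{-R/7}$.

Expand the other copies of $g$ in characters. Each involves at most $4q^{2R}$ characters, so its coefficients have absolute sum at most $2q^R$.

In each resulting term, let $E$ be the lcm of the conductors. Then $\deg E\le tR=r/20$. Condition on the coordinates of all the $x_v$ at the primes dividing $E$. The characters become constants, and by property 3 the remaining mean is the one in Lemma 10. Therefore
$$|\Lambda^\circ(g)|\le(2q^R)^tq^{2-r/5}+C^{m+1}q^{-R/7}\le C^{m+1}q^{2-R/7}.\tag{20}$$

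**Step 2: comparing the two laws.** Expand $\nu_P^\circ=\nu_P+(\nu_P^\circ-\nu_P)$ over the primes of degree at most $R$. The terms are indexed by squarefree products $L$ of these primes.

For $z\in\Omega_L$, write $g_z=g(z,\cdot)$, regarded as a function on $\Omega$. The measure $\bigotimes_{P\mid L}|\nu_P^\circ-\nu_P|$ has mass at most $|L|^{-2}$. It is translation invariant, so each of its single-vertex marginals is a multiple of uniform measure. By Lemma 8(a), bounding a maximum by a sum,
$$\Lambda(g)\le|\Lambda^\circ(g)|+t\sum_{L\ne1}|L|^{-2}\,\mathbb E_z\Lambda(g_z).\tag{21}$$
By Hölder and Lemma 9, $\mathbb E_z\Lambda(g_z)\le\|g\|_t^t\le C^m$. So the terms with $\deg L>R/2$ total at most $C^{m+1}q^{-R/2}$.

**Step 3: changing scale.** Suppose $\ell=\deg L\le R/2$. Let $g'$ be the sum of the $f_{EM}$, where $E\mid L$ and $M$ is squarefree, coprime to $L$, and of degree at most $R/2$. This is a subsum of $g$, and $g_z-g'_z$ involves only conductors of degree greater than $R/2$. Telescoping, with Lemmas 8(c) and 9, gives
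$$\mathbb E_z|\Lambda(g_z)-\Lambda(g'_z)|\le tq^{-R/14}\,\mathbb E_z\big(\|g_z\|_{2t}+\|g'_z\|_{2t}\big)^t\le C^{m+1}q^{-R/14}.$$

For $a\in S_{km}$, define $f^a(y)=f(a+L^ky)$ on $S_{k(m-\ell)}$. This is the indicator of a free set, because $L^kb^k=(Lb)^k$. Let $u\in\Omega^\times$ equal $L^{-1}$ at primes not dividing $L$, and $1$ elsewhere. Let $\mathbb E_L$ denote averaging over the coordinates at primes dividing $L$.

In (16), take $E=L$, replace $a$ by $a+L^ky$, and average over $y$. The substitution $\gamma\mapsto\gamma(L^k\,\cdot)$ permutes the characters of each conductor coprime to $L$. Hence
$$g'_z(x)=\mathop{\mathbb E}_{a\equiv z\ (L)}\big(\mathbb E_Lf^a_{\le R/2}\big)\big(u^k(x-a)\big).$$
Lemma 8(b) now gives $\Lambda(g'_z)\le\max_a\Lambda(f^a_{\le R/2})$. Since $R/2\le\delta(m-\ell)$, another application of Lemmas 8(c) and 9 gives
$$\Lambda(f^a_{\le R/2})\le\Phi(m-\ell)+C^{m+1}q^{-R/14}.$$
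There are at most $2q^\ell$ divisors $L$ of degree $\ell$. Substituting these bounds and (20) into (21) proves (19).

**Step 4: induction.** For large $C_0$ and all $m\ge0$,
$$C^{m+1}q^{2-\delta m/14}\le\tfrac12q^{3-\delta m/15},\qquad
2t\sum_{\ell\ge1}q^{-(1-\delta/15)\ell}\le\tfrac12.$$
Induction in (19) yields $\Phi(m)\le q^{3-\delta m/15}$. Combining $\alpha_m^t\le\Phi(m)$ with (6), we obtain
$$\alpha_m^{t+12}\le q^{-1-\delta m/15}\le q^{-\delta(m+1)/15}.$$
Since $\delta/(15(t+12))>10^{-25}$, Theorem 1 follows from (3). ∎

## References

[B] E. Bombieri, *On exponential sums in finite fields, II*, Invent. Math. 47 (1978), 29–39.

[BLW] P.-Y. Bienvenu, T. H. Lê and G. Wathodkar, *A generalization of Sárközy's theorem in function fields*, arXiv:2609.12499.

[FILS] J. Fröhlich, R. Israel, E. Lieb and B. Simon, *Phase transitions and reflection positivity I*, Comm. Math. Phys. 62 (1978), 1–34.

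[FLMMR] S. Fan, A. Lott, Á. Magyar, M. Matolcsi and I. Z. Ruzsa, *On the van der Corput property for cubes*, arXiv:2611.05267.

[G] B. Green, *Sárközy's theorem in function fields*, arXiv:1605.07263.

[GS] B. Green and M. Sawhney, *New bounds for the Furstenberg–Sárközy theorem*, arXiv:2411.17448.

[H] C. Hooley, *On the number of points on a complete intersection over a finite field*, with an appendix by N. Katz, J. Number Theory 38 (1991), 338–358.

[KLLM] P. Keevash, N. Lifshitz, E. Long and D. Minzer, *Hypercontractivity for global functions and sharp thresholds*, J. Amer. Math. Soc. 37 (2024).

[LS] A. Li and L. Sauermann, *Sárközy's theorem in various finite field settings*, arXiv:2212.12754.

[N] E. Naslund, *Paley graphs and Sárközy's theorem in function fields*, arXiv:2203.01293.

[O1] OpenAI, *A power saving for square-difference-free sets*, preprint, 2026, github.com/openai/math.

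[O2] OpenAI, *A power saving for intersective polynomial differences with an exponent depending only on the degree*, preprint, 2026, github.com/openai/math.

[S] W. Sawin, *The asymptotic in Waring's problem over function fields via a singular locus in the circle method*, arXiv:2412.14053.
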